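\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\kb}{\overline{k}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\mult}{mult}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title[Arithmetic unlikely intersections in families]
{Arithmetic unlikely intersections\\ in families of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

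\begin{document}
\maketitle

Let $\cA$ be an abelian scheme without isotrivial factor over an arithmetic
variety of dimension $n$, and let $Q$ be a section. We count the isolated
points at which $Q$ meets the zero section, each weighted by the logarithm of
the cardinality of its residue field. The arithmetic B\'ezout Theorem bounds
this count by the $n$-th power of the N\'eron--Tate height of $Q$. We lower the
exponent whenever $Q$ generates an algebraic group of dimension greater than
$n$, that is, whenever the intersection is unlikely.

The proof applies Stepanov's method to all primes at once, on the universal
vector extension of $\cA$. We obtain, for points counted without multiplicity,
the analogue for such families of a conjecture of Campagna and Dill, with a
power saving. We also bound from below the order of a section at the points of
characteristic $p$, for almost all $p$.

\section{Introduction}

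An arithmetic variety is an integral scheme, flat and of finite type over $\Z$.
Let $\cS$ be an arithmetic variety of dimension $n$ with function field $k$.
Let $\cA\to\cS$ be an abelian scheme of relative dimension $g$, with generic
fibre $A$. For $Q\in A(k)$, let $r(Q)$ be the dimension of the Zariski closure
of $\Z Q$ in $A$. We use the following terms:
\begin{itemize}
\item $A$ has \emph{no isotrivial factor} if no simple factor of $A_{\kb}$ is
isogenous to an abelian variety defined over $\overline\Q$;
\item $Q$ is \emph{weak-transverse} if $r(Q)=g$.
\end{itemize}
We assume throughout that $A\ne0$ has no isotrivial factor. Then $n\ge2$, and
$A(k)$ is finitely generated by the Lang--N\'eron Theorem. We fix a norm
$\|\cdot\|$ on $A(k)\otimes\R$, for instance the square root of a
N\'eron--Tate height.

For a section $Q\in\cA(\cS)$ we define
$$Z(Q)=\{x\in\cS : Q(x)=0\},\qquad
e(Q)=\sum_{x\text{ isolated in }Z(Q)}\log\#\mathbb{F}_x ,$$
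where $\mathbb{F}_x$ is the residue field. The arithmetic B\'ezout Theorem gives
\begin{equation}\label{trivial}
e(Q)\ll(1+\|Q\|)^{2n}.
\end{equation}
If $r(Q)>n$, a count of dimensions suggests that $Z(Q)$ is empty. This cannot be
true in general, because each closed point of $\cS$ lies in $Z(NQ)$ for some
$N\ge1$. The question is whether one can improve on (\ref{trivial}).

The model for such a statement is the bound
$\log\gcd(a^N-1,b^N-1)=o(N)$, proved by Bugeaud, Corvaja and Zannier \cite{BCZ}
for multiplicatively independent integers $a,b$. Silverman \cite{Sil} studied
its conjectural analogue for other group schemes. In these problems the base
has dimension one. Campagna and Dill \cite{CD} consider subschemes of any
dimension of a split torus over a ring of integers. They prove the counterpart
of (\ref{trivial}), and they conjecture that for unlikely intersections the
constant can be taken arbitrarily small, up to an additive term. They prove the
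conjecture in dimension one.

For varying abelian varieties, much is known about the part of $Z(Q)$ of
characteristic zero, from the work of Masser and Zannier \cite{MZ} to the
relative Manin--Mumford Theorem of Gao and Habegger \cite{GH}. Results of this
type have been transferred to almost all characteristics by Shparlinski
\cite{Shp}, by Kerr, Mello and Shparlinski \cite{KMS} and by Barroero, Capuano,
M\'erai, Ostafe and Sha \cite{BCMOS}. The transfer rests on the size of a
resultant, hence on a bound of B\'ezout type. As far as we know, no improvement
on (\ref{trivial}) along the multiples of a weak-transverse section has been
obtained for any family without isotrivial factor.

We prove that a power is saved in the whole unlikely range.

\begin{thm}\label{main}
There exist $\delta>0$ and $C>0$ such that
$$e(Q)\le C\,\|Q\|^{2n-\delta}$$
for every section $Q\in\cA(\cS)$ with $r(Q)>n$.
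\end{thm}

As an example, take the three points with abscissas $2,3,5$ on the Legendre
curve $y^2=x(x-1)(x-\lambda)$. They are defined over independent quadratic
extensions of $\overline\Q(\lambda)$ and form a weak-transverse section $P$ of
the cube of the curve. Here $n=2$ and $g=3$. Up to a bounded factor, $e(NP)$
counts with weight $\log p$ the isolated pairs $(p,\lambda)$, with
$\lambda\in\overline{\mathbb{F}}_p$, at which $N$ kills all three points. The
resultant of two division polynomials gives $O(N^4)$, and Theorem \ref{main}
gives $O(N^{4-\delta})$.

In terms of subgroup schemes the result reads as follows. We fix a norm
$|\cdot|$ on $\End(A)\otimes\R$.

\begin{thm}\label{subgroups}
Let $\cV\subset\cA$ be an integral closed subscheme dominating $\cS$. Suppose
that no component of $\cV_{\kb}$ lies in a proper algebraic subgroup of
$A_{\kb}$. There exist $\delta>0$ and $C>0$ such that
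$$\sum_{x\text{ isolated in }\cV\cap\ker u}\log\#\mathbb{F}_x
\le C\,|u|^{2\dim\cV-\delta}$$
for every $u\in\End(\cA/\cS)$ with $\dim u(A)>\dim\cV$.
\end{thm}

We also obtain a form of the relative Manin--Mumford Theorem modulo primes.

\begin{thm}\label{orders}
Suppose that $g>n$ and that $P\in\cA(\cS)$ is weak-transverse. There exist a
dense open $\cS^\circ\subset\cS$ and $\delta>0$ with the following property. For
all primes $p$ in a set of density one and all
$x\in\cS^\circ(\overline{\mathbb{F}}_p)$, the order of $P(x)$ is at least
$p^{\frac1{2n+1}+\delta}$.
\end{thm}

The bound (\ref{trivial}) only gives the exponents smaller than $\frac1{2n+1}$.
We stress two limitations. Points are counted without multiplicity, as in
\cite[Theorem 1.1]{CD}, whereas the conjecture in \cite{CD} includes
multiplicities. Moreover our $\delta$ is small and depends on $A$.

\medskip

The idea of the proof goes back to Stepanov \cite{Ste}. Suppose that $Q$ is
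weak-transverse and $\|Q\|\le N$, and let $T$ be a small power of $N$. We
construct a function on $\cS$, of degree and logarithmic height $O(TN^2)$, whose
derivatives in a fixed direction vanish on $Z(Q)$ up to an order comparable to
$T^g$. B\'ezout's Theorem then loses a factor $T^n$ and gains a factor $T^g$.
For curves in a torus over a single field of characteristic $p$, derivatives
were used to a similar effect by Corvaja and Zannier \cite{CZ}.

There are two difficulties.
\begin{itemize}
\item In a varying family, the equation $Q(x)=0$ does not determine the
derivatives of $Q$ at $x$. They depend on $g$ further parameters, which live in
the universal vector extension. We compensate by using derivatives of theta
functions along the fibres. These supply many new unknowns and hardly increase
the size of the function.
\item The function must not vanish identically modulo too many primes. We show
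that this can fail only if $Q$ is close to a proper algebraic subgroup. In that
case $Z(Q)$ lies on a small hypersurface for a different reason.
\end{itemize}
For the second point we use the differential approach to the Mordell--Lang
problem of Buium \cite{Bui} and Hrushovski \cite{Hru}, in the form given by
Pillay and Ziegler \cite{Pil,PZ}. We also approximate a projector by an
endomorphism of small norm, a technique used for unlikely intersections by Viada
\cite{Via}.

Section 2 collects the tools. Section 3 divides the proof into steps and carries
out all but the zero estimate, which occupies Section 4. We finish the proof of
Theorem \ref{main} in Section 5 and deduce the other two theorems in Section 6.

\section{Preliminaries}

\subsection{Functions and their size}\label{sizes}

Let $R$ be a finitely generated ring with a fixed finite set of generators. The
\emph{size} $s(f)$ of $f\in R$ is the least $H\ge1$ such that $f$ is an integer
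polynomial in the generators, of degree at most $H$, the absolute values of whose
coefficients have sum at most $e^H$. For a fixed ring homomorphism $u$ and a
fixed derivation $D$ of $R$ we have
\begin{equation}\label{rules}
\begin{aligned}
s(f_1f_2)&\le s(f_1)+s(f_2), & s(f_1+\dots+f_r)&\le\max_i s(f_i)+\log r,\\
s(u(f))&\ll s(f), & s(Df)&\le s(f)+\log s(f)+O(1).
\end{aligned}
\end{equation}
In particular, a determinant of order $r$ with entries of size at most $H$ has
size at most $r(H+\log r)$. This will bound the solutions of linear systems given
by Cramer's rule.

\subsection{Subschemes and their weight}

The generators embed $\Spec R$ in $\mathbb{A}^a_\Z\subset\mathbb{P}^a_\Z$. Let
$X\subset\Spec R$ be an integral closed subscheme. Let $h(X)\ge0$ be the Faltings
height of its closure for the Fubini--Study metric, and let $\deg X$ be the
degree of $X_\Q$, which is zero if $X_\Q$ is empty. The \emph{weight} of $X$ is
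$$w(X)=\deg X+h(X).$$
If $X$ lies over a prime $p$, its weight is $\log p$ times its degree over
$\mathbb{F}_p$. For a closed point, $w(x)=\log\#\mathbb{F}_x$.

Let $f\in R$ be non-zero on $X$, with divisor $\sum n_WW$ on $X$. The formula for
the height of a hypersurface section \cite[\S3]{BGS} gives
\begin{equation}\label{section}
\sum n_W\,w(W)\le 2\,s(f)\,w(X).
\end{equation}
For an ideal $I\subset R$ and a component $Y$ of $X\cap V(I)$, we write
$\mult_Y(I,X)\ge1$ for the Samuel multiplicity of $I$ in the local ring
$\cO_{X,Y}$.

\begin{lem}\label{bezout}
Suppose that $I$ is generated by elements of size at most $H$, where $H\ge1$.
Then
$$\sum_Y\mult_Y(I,X)\,w(Y)\le(2H)^q\,w(X),$$
where $Y$ runs over the components of $X\cap V(I)$ of codimension $q$ in $X$.
\end{lem}

\begin{proof}
The claim is clear if $q=0$ or if $X\subset V(I)$. Otherwise take a generator $f$
which is non-zero on $X$, with divisor $\sum n_WW$. For $O=\cO_{X,Y}$, the
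inclusion $fI^j\subset I^{j+1}$ gives
$$\len O/(f,I^{j+1})\ge\len O/I^{j+1}-\len O/I^j .$$
Hence the multiplicity of $I$ in $O$ is at most its multiplicity in $O/(f)$. By
the associativity formula,
$$\mult_Y(I,X)\le\sum_{W\supset Y}n_W\mult_Y(I,W).$$
For $W\supset Y$, the scheme $Y$ is a component of $W\cap V(I)$ of codimension
$q-1$ in $W$. We conclude by induction on $q$ and (\ref{section}).
\end{proof}

\subsection{The universal vector extension}\label{ext}

Fix a symmetric very ample line bundle $L$ on $A$ such that
$\mathrm{Sym}^2H^0(L)\to H^0(L^2)$ is onto. Choose a basis
$\theta_0,\dots,\theta_\nu$ of $H^0(L)$ with $\theta_i(0)=0$ for $i\ge1$. We put
$$U=\{\theta_0\ne0\},\qquad f_i=\theta_i/\theta_0,\qquad
\cP_x=\tau_x^*L\otimes L^{-1},$$
where $\tau_x$ is the translation by $x$. Let $D_1,\dots,D_g$ be a basis of the
invariant vector fields on $A$.

Let $G$ be the group of pairs $(x,\nabla)$, where $x\in A$ and $\nabla$ is a
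connection on $\cP_x$. The group law is the tensor product. By \cite{MM}, $G$ is
the pull-back of the universal vector extension of the dual variety under the
isogeny $x\mapsto\cP_x$. As $k$ has characteristic zero, $G$ is the universal
vector extension of $A$.

We need coordinates on the preimage $G_U$ of $U$. Consider the affine variety
$$W=\{(x,y)\in U\times U : x+y\in U\}.$$
For $x\in U$, the section $\sigma_x=\tau_x^*\theta_0/\theta_0$ is a frame of
$\cP_x$ on the set of $y$ with $(x,y)\in W$. Two connections differ by an
invariant form. Therefore
\begin{equation}\label{zeta}
\nabla_{D_l}\sigma_x=\big(\zeta_l(x,\nabla)+b_l(x,y)\big)\,\sigma_x,
\end{equation}
where $b_l\in\cO(W)$ is independent of $\nabla$ and $b_l(x,0)=0$. Moreover
$\cO(G_U)$ is the polynomial ring $\cO(U)[\zeta_1,\dots,\zeta_g]$.

We recall the differential structure of $G$; see \cite{MM} and the appendix of
\cite{BP}.
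\begin{itemize}
\item A derivation $\partial$ of $k$ lifts canonically to a derivation $\xi$ of
$\cO_G$, compatible with the group law.
\item There is a homomorphism $z\mapsto v(z)$ from $G(k)$ to the invariant vector
fields on $G$, the logarithmic derivative, such that
\begin{equation}\label{chain}
\partial\big(f(z)\big)=\big((\xi+v(z))f\big)(z)
\end{equation}
for $f$ regular at $z$. The translation by $z$ carries $\xi$ to $\xi+v(z)$.
\item For a family over a complex curve, $G_s=H_1(A_s,\C)/H_1(A_s,\Z)$ as a
complex Lie group, and the flow of $\xi$ is the parallel transport of homology.
\end{itemize}

\subsection{Coordinates of sections}

The choices of $L$, $\theta_i$, $U$ and $\cP_x$ make sense over any field. In the
next lemma we allow any abelian scheme over an integral scheme $\cT$ of finite
type over $\Z$, possibly of positive characteristic. After shrinking $\cT$, the
$\theta_i$ embed the abelian scheme in $\mathbb{P}^\nu_\cT$ with zero section
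$(1:0:\dots:0)$. We write $\cU=\{\theta_0\neq0\}$.

\begin{lem}\label{coord}
Let $\Gamma$ be a finitely generated abelian group, with a norm on
$\Gamma\otimes\R$ and a homomorphism to the group of sections over $\cT$. There
exist a dense affine open $\Spec R\subset\cT$ and, over it, an affine
neighbourhood $\Spec R_1\subset\cU$ of the zero section, such that the following
holds for all $N\ge1$ and all $Q\in\Gamma$ with $\|Q\|\le N$.
\begin{itemize}
\item[i.] The bundle $\cP_Q$ has a frame $\omega_Q$ on $\Spec R_1$ such that
$$\tau_Q^*\theta_i/\theta_0=\Psi_{Q,i}\,\omega_Q,\qquad
\Psi_{Q,i}\in R_1,\qquad s(\Psi_{Q,i})\ll N^2 .$$
The restrictions $\psi_{Q,i}\in R$ of the $\Psi_{Q,i}$ to the zero section have
size $O(N^2)$. On $\Spec R$ we have $Z(Q)=V(\psi_{Q,1},\dots,\psi_{Q,\nu})$, and
$\psi_{Q,0}$ vanishes nowhere on $Z(Q)$.
\item[ii.] In characteristic zero, $Q$ has a lift $Q^\natural=(Q,\nabla_Q)$ to
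$G$ with the following property. Define $\eta_Q=(\eta_{Q,l})_l$ by
$\nabla_{Q,D_l}\,\omega_Q=\eta_{Q,l}\,\omega_Q$. Then $\eta_Q\in R_1^g$ and
$$Q^\natural=\sum_{\epsilon\in\Gamma_0}n_\epsilon\,\epsilon^\natural,\qquad
\eta_Q=\sum_{\epsilon\in\Gamma_0}n_\epsilon\,\eta_\epsilon,\qquad
\sum|n_\epsilon|\ll N,$$
with integers $n_\epsilon$ and a fixed finite set $\Gamma_0\subset\Gamma$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\Gamma=\Z^r\oplus\Gamma_{\rm tors}$. Let $\Gamma_j$ be the finite set of
elements whose coordinates in $\Z^r$ have absolute value at most $2^j$.

Since $L$ is symmetric, the pull-back of $L\boxtimes L$ under
$(x,x')\mapsto(x+x',x-x')$ is isomorphic to $L^2\boxtimes L^2$. Under a fixed
isomorphism,
\begin{equation}\label{biquad}
\theta_i(x+x')\,\theta_{i'}(x-x')=B_{ii'}\big(\theta(x),\theta(x')\big)
\end{equation}
with forms $B_{ii'}$ of bidegree $(2,2)$. For $\epsilon\in\Gamma_0$ we choose a
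frame $\omega_\epsilon$ near the origin and, in characteristic zero, a connection
$\nabla_\epsilon$. We take $R$ and $R_1$ so that all these data are defined over
them. The $\theta_i$ have no common zero, so there are $u_{\epsilon,i}\in R_1$
with $\sum_iu_{\epsilon,i}\Psi_{\epsilon,i}=1$.

We proceed by induction on $j$. An element $Q\in\Gamma_j\setminus\Gamma_{j-1}$
can be written as $Q_1+Q_2$ with $Q_1,Q_2\in\Gamma_{j-1}$ and
$\epsilon=Q_1-Q_2\in\Gamma_0$. Pull back (\ref{biquad}) by $y\mapsto(Q_1+y,Q_2)$,
and trivialize $Q_2^*L$ by the coordinates $\psi_{Q_2,i}$. This gives an
isomorphism $\cP_Q\otimes\cP_\epsilon\cong\cP_{Q_1}^2$. We define $\omega_Q$ and
$\nabla_Q$ by requiring that it respect frames and connections. Then
$$\Psi_{Q,i}=\sum_{i'}u_{\epsilon,i'}B_{ii'}(\Psi_{Q_1},\psi_{Q_2}),\qquad
Q^\natural=2Q_1^\natural-\epsilon^\natural,\qquad
\eta_Q=2\eta_{Q_1}-\eta_\epsilon .$$
Let $s_j$, $s'_j$ and $s''_j$ be the maxima over $\Gamma_j$ of $s(\psi_{Q,i})$,
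$s(\Psi_{Q,i})$ and $\sum|n_\epsilon|$. Restricting the first formula to the zero
section gives $s_j\le4s_{j-1}+O(1)$, so $s_j\ll4^j$. Then
$s'_j\le2s'_{j-1}+O(4^j)$, so $s'_j\ll4^j$. Finally $s''_j\le2s''_{j-1}+1$, so
$s''_j\ll2^j$. Each $Q$ with $\|Q\|\le N$ lies in some $\Gamma_j$ with $2^j\ll N$.

The claims on $Z(Q)$ hold because the $\psi_{Q,i}$ are homogeneous coordinates of
$Q$ without common zero.
\end{proof}

The conclusions persist if we shrink $\Spec R$. We now return to $\cA\to\cS$.

\begin{lem}\label{strata}
Let $\cT\subset\cS$ be closed. For $N\ge1$ and $Q\in\cA(\cS)$ with $\|Q\|\le N$,
the points of $\cT$ contribute $O(N^{2\dim\cT})$ to $e(Q)$. In particular
(\ref{trivial}) holds.
\end{lem}

\begin{proof}
By Noetherian induction, $\cT$ is a finite union of locally closed integral
affine subschemes $X$ on which Lemma \ref{coord} i. holds for $\Gamma=\cA(\cS)$.
An isolated point of $Z(Q)$ lying in $X$ is isolated in $X\cap Z(Q)$. Apply Lemma
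\ref{bezout} with $q=\dim X$.
\end{proof}

\subsection{A derivation and a height}\label{deriv}

Put $d=n-1\ge1$.

\begin{lem}\label{direction}
There is a transcendence basis $t_1,\dots,t_d$ of $k$ such that no simple factor
of $A_{\kb}$ is isogenous to an abelian variety defined over the algebraic
closure $k_1$ of $\Q(t_2,\dots,t_d)$.
\end{lem}

\begin{proof}
Polarize each simple factor $A_i$. By hypothesis, its moduli point has a
transcendental coordinate $j_i\in\kb$. Start from any transcendence basis. The
vectors $a\in\Q^d$ with $\sum a_l\,\partial j_i/\partial t_l=0$ form a proper
subspace. After a linear change of the basis, we therefore have
$\partial j_i/\partial t_1\ne0$ for all $i$, so $j_i\notin k_1$. A polarized
abelian variety isogenous to one over $k_1$ is itself defined over $k_1$, which
proves the lemma.
\end{proof}

We fix such a basis and put $\partial=\partial/\partial t_1$. The prime divisors
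of $\mathbb{P}^d_\Q$ define a Weil height on
$\kb=\overline{\Q(t_1,\dots,t_d)}$. A root of a non-zero polynomial in
$\Q[t_1,\dots,t_d][X]$ of total degree $\Delta$ has height at most $\Delta$. Let
$\hat h$ be the associated N\'eron--Tate height on $A(\kb)$ with respect to $L$.
As $A$ has no isotrivial factor, $\hat h$ is positive definite on $A(k)\otimes\R$;
see \cite[\S9]{Con}. All norms on this space are equivalent, so we may assume
that $\|\cdot\|=\hat h^{1/2}$.

\section{The proof of Theorem \ref{main}: The main steps}

We shall cover $Z(Q)$ by subschemes of small total weight.

\begin{propo}\label{cover}
Suppose that $g>n$ and that all endomorphisms of $A_{\kb}$ are defined over $k$.
There exist $\delta>0$ and a dense affine open $\Spec R\subset\cS$, over which all
points of $A(k)$ extend to sections, with the following property. Let $N$ be
large, and let $Q\in A(k)$ be weak-transverse with $\|Q\|\le N$. Then the closed
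points of $Z(Q)\subset\Spec R$ are covered by finitely many integral closed
subschemes $Y$ such that
$$\sum_Y w(Y)\,N^{2\dim Y}\ll N^{2n-\delta}.$$
\end{propo}

The steps are the following.
\begin{itemize}
\item[(0)] Proposition \ref{cover} implies Theorem \ref{main}.
\item[(1)] There is a function $F$ on $G_U$ such that $F(Q^\natural)$ has a small
numerator, which vanishes to high order on $Z(Q)$ (Proposition \ref{aux}).
\item[(2)] If $Q$ is close to a proper algebraic subgroup, then a non-zero
endomorphism maps $Q$ to a point of much smaller norm (Proposition \ref{approx}).
\item[(3)] Otherwise, the ideal generated by the derivatives of $F$ contains a
small non-zero element of $R$ (Proposition \ref{zero}).
\end{itemize}

\medskip
\noindent\fbox{Part (0)}
By Lemma \ref{strata}, removing a proper closed subset of $\cS$ changes $e(Q)$ by
$O((1+\|Q\|)^{2n-2})$. Passing to a finite \'etale cover does not decrease $e(Q)$.
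We may therefore assume that:
\begin{itemize}
\item $\cS$ is affine, and Lemma \ref{coord} i. holds on $\cS$ for $\Gamma=A(k)$;
\item there is an isogeny $\cA\to\prod\cA_i$, where the generic fibres $A_i$ are
geometrically simple and all homomorphisms between them are defined over $k$.
\end{itemize}
For a set $J$ of indices, let $u_J:\cA\to\cA_J=\prod_{i\in J}\cA_i$ be the induced
map.

Let $r(Q)>n$, and let $B$ be the identity component of the closure of $\Z Q$.
Choose $J$ maximal such that $u_J(B)=A_J$. The kernel of $u_J$ on $B$ is finite:
otherwise it would map onto some $A_i$ with $i\notin J$, and $J$ would not be
maximal. Hence $\dim A_J=r(Q)>n$, and $u_J(Q)$ is weak-transverse in $A_J$.

Take $N\ll\|Q\|$ which bounds the norms of both $Q$ and $u_J(Q)$. We may assume
$N$ large, as only finitely many $Q$ have bounded norm. Apply Proposition
\ref{cover} to $\cA_J$ and $u_J(Q)$. Since $Z(Q)\subset Z(u_J(Q))$, each isolated
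point of $Z(Q)$ in $\Spec R$ is an isolated point of $Y\cap Z(Q)$ for some $Y$ in
the cover. Lemmas \ref{bezout}, \ref{coord} and \ref{strata} give
$$e(Q)\ll N^{2n-2}+\sum_Yw(Y)N^{2\dim Y}\ll N^{2n-\min(\delta,2)}.$$
There are finitely many sets $J$, so Theorem \ref{main} follows.

\medskip
\noindent\textbf{Setting.}
Until the end of Section 5 we assume the hypotheses of Proposition \ref{cover}. We
choose $\Spec R$ so small that:
\begin{itemize}
\item $R$ is regular, contains $t_1,\dots,t_d$ and is stable under $\partial$;
\item the points of $A(k)$ and the endomorphisms of $A$ extend over $R$, and Lemma
\ref{coord} holds for $\Gamma=A(k)$;
\item the $D_l$ preserve $R_1$; acting on the variable $y$, they also preserve the
ring of the model of $W$ over $R$, and this ring contains the $b_l$;
\item $\xi$ and the $v(\epsilon^\natural)$, for $\epsilon\in\Gamma_0$, preserve the
ring
$$R^\natural=\cO(\cU)[\zeta]=R[f_1,\dots,f_\nu][\zeta_1,\dots,\zeta_g].$$
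\end{itemize}
We include the $t_i$ among the generators of $R$. As generators of $R^\natural$ we
take those of $R$, the $f_i$ and the $\zeta_l$.

Let $0<\delta<1/2$ and put
$$T=\lceil N^\delta\rceil .$$
The letter $c$ denotes positive constants which may change from line to line. They,
and the implied constants, do not depend on $N$, $Q$ or $\delta$. Only finitely
many of them occur, so we can fix $\delta$ small enough that every power $T^c$ below
is at most $N^{1/2}$. We take $N$ large in terms of $\delta$. In particular $T$ is
large and $\log N\le T$.

We fix $Q$ as in Proposition \ref{cover} and drop the index $Q$ from $\Psi$,
$\psi$, $\omega$ and $\eta$. If $\psi_0=0$ then $Z(Q)$ is empty, so we assume
$\psi_0\ne0$. We have $\sigma_Q=\Psi_0\,\omega$, hence
$$f_i(Q^\natural)=\psi_i/\psi_0,\qquad
\zeta_l(Q^\natural)=\big(D_l\Psi_0/\Psi_0+\eta_l\big)\big|_{y=0}.$$
So the evaluation at $Q^\natural$ is a homomorphism of $R$-algebras
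$R^\natural\to R[1/\psi_0]$. We put
\begin{equation}\label{xiQ}
\xi_Q=\xi+v(Q^\natural)=\xi+\sum_{\epsilon\in\Gamma_0}n_\epsilon\,v(\epsilon^\natural).
\end{equation}
This is a derivation of $R^\natural$. By (\ref{chain}),
\begin{equation}\label{intertwine}
\partial\big(f(Q^\natural)\big)=(\xi_Qf)(Q^\natural)\qquad\text{for }f\in R^\natural .
\end{equation}
Consider the operators $\partial$, $\xi_Q$, $D_l+T\eta_l$ and
$D_l+T(\zeta_l+b_l)$. By (\ref{rules}) and Lemma \ref{coord} ii., each of them adds
$O(\log N)$ to the size of an element of size $N^{O(1)}$.

\medskip
\noindent\fbox{Part (1)}

\begin{propo}\label{aux}
There exist an integer $m$ with $T^g\ll m\ll T^g$ and a non-zero $F\in R^\natural$
with $s(F)\le T^c$, such that
$$\varphi=\psi_0^T\,F(Q^\natural)$$
lies in $R$ and, for $0\le j<m$:
\begin{itemize}
\item[i.] $\partial^j\varphi$ vanishes on $Z(Q)$;
\item[ii.] $s(\partial^j\varphi)\ll TN^2$.
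\end{itemize}
\end{propo}

\begin{proof}
Put $m=\lfloor c_0T^g\rfloor$, with a small constant $c_0$. We may suppose
$f_1,\dots,f_g$ algebraically independent over $k$. Let $M$ run over the monomials
of degree at most $T$ in these functions, and let $\alpha$ run over
$\{0,\dots,m-1\}^g$. Define
$$\Phi_{\alpha,M}=\Big[\prod_{l=1}^g\big(D_l+T(\zeta_l+b_l)\big)^{\alpha_l}
\,M(x+y)\Big]_{y=0}\in R^\natural .$$
Here the $D_l$ act on $y$, and the factors are taken in a fixed order. We have
$s(\Phi_{\alpha,M})\le T^c$. The part of $\Phi_{\alpha,M}$ of highest degree in
$\zeta$ is $T^{|\alpha|}\zeta^\alpha M(x)$. Hence the $\Phi_{\alpha,M}$ are linearly
independent over $k$. Their number lies between $m^gT^g/g!$ and $T^c$.

We look for $F=\sum a_{\alpha,M}\Phi_{\alpha,M}$, with $a_{\alpha,M}\in R$, such that
\begin{equation}\label{vanish}
\xi_Q^jF\in\mathfrak{n}=(f_1,\dots,f_\nu)R^\natural\qquad\text{for }0\le j<m.
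\end{equation}
Note that $R^\natural/\mathfrak{n}=R[\zeta]$. Since $\xi_Q$ acts on the coefficients
as $\partial$, the conditions (\ref{vanish}) are not $R$-linear as they stand. We
replace them by linear ones.

Write $\overline f\in R[\zeta]$ for the class of $f\in R^\natural$, and extend
$\partial$ to $R[\zeta]$ by $\partial\zeta_l=0$. Put
$$\Lambda_j(f)=\sum_{i=0}^j\binom ji(-\partial)^{j-i}\,\overline{\xi_Q^if}.$$
Then $\Lambda_0(f)=\overline f$ and
$\Lambda_{j+1}=\Lambda_j\circ\xi_Q-\partial\circ\Lambda_j$. Both $\xi_Q$ and
$\partial$ restrict to $\partial$ on $R$, so by induction each $\Lambda_j$ is
$R$-linear. The defining formula is triangular, so (\ref{vanish}) is equivalent to
$$\sum a_{\alpha,M}\,\Lambda_j(\Phi_{\alpha,M})=0\qquad\text{for }0\le j<m.$$

By (\ref{xiQ}), the derivation $\xi_Q$ raises the degree in $\zeta$ by at most a
constant. So $\Lambda_j(\Phi_{\alpha,M})$ has degree $O(m)$ in $\zeta$. Equating
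coefficients gives $O(m^{g+1})$ linear equations over $R$, with entries of size at
most $T^c$. The implied constant does not depend on $c_0$. For $c_0$ small there are
thus fewer equations than unknowns. Cramer's rule gives a non-zero solution with
$s(a_{\alpha,M})\le T^c$. Then $F\ne0$ and $s(F)\le T^c$.

We now evaluate at $Q^\natural$. By (\ref{zeta}), $\Phi_{\alpha,M}(x,\nabla)$ is the
value at $y=0$ of
$$\nabla_{D_1}^{\alpha_1}\cdots\nabla_{D_g}^{\alpha_g}
\big(M(x+y)\,\sigma_x^T\big)\big/\sigma_x^T ,$$
where $\nabla$ acts on $\cP_x^T$. Let $M^h$ be the homogenization of $M$ in degree
$T$. For $x=Q$ we have $M(Q+y)\,\sigma_Q^T=M^h(\Psi)\,\omega^T$. Computing in the
frame $\omega^T$, we find
$$\psi_0^T\,\Phi_{\alpha,M}(Q^\natural)=
\Big[\prod_{l=1}^g(D_l+T\eta_l)^{\alpha_l}M^h(\Psi)\Big]_{y=0}.$$
The right-hand side lies in $R$ and has size $O(TN^2+m\log N)$. Therefore
$\varphi\in R$, and $s(\partial^j\varphi)\ll TN^2+T^c\ll TN^2$ for $j<m$. This is ii.

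At a point of $Z(Q)$, the function $\psi_0$ is a unit and all $f_i(Q^\natural)$
vanish. By (\ref{intertwine}) and (\ref{vanish}), so does
$\partial^j(F(Q^\natural))$ for $j<m$. The Leibniz rule gives i.
\end{proof}

\noindent\fbox{Part (2)}
The next statement is an instance of the approximation of morphisms used in
\cite{Via}.

\begin{propo}\label{approx}
Let $y\in A(\kb)$ be such that $y-Q$ lies in a proper algebraic subgroup of
$A_{\kb}$. Then there is a non-zero $u\in\End(A)$ with
$$\|u(Q)\|\ll T^c\|y\|+N/T .$$
\end{propo}

\begin{proof}
A positive multiple of $y-Q$ lies in a proper abelian subvariety $B$. Let $B^\perp$
be its complement with respect to $L$. Let $\pi\in\End(A)\otimes\Q$ be the projector
onto $B^\perp$ with kernel $B$. The two subvarieties are orthogonal for $\hat h$,
hence $\|\pi Q\|=\|\pi y\|\le\|y\|$.

We use the Rosati norm on $\End(A)\otimes\R$. As $\pi$ is a symmetric idempotent,
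$|\pi|^2=2\dim B^\perp\ge2$. Let $b$ be the rank of $\End(A)$. By Dirichlet's
Theorem, there are an integer $1\le q\le T^b$ and $u\in\End(A)$ with
$|q\pi-u|\ll1/T$. Since $T$ is large, $u\ne0$. Finally
$$\|u(Q)\|\le q\|\pi Q\|+\|(u-q\pi)Q\|\ll T^b\|y\|+N/T .\qedhere$$
\end{proof}

\section{The proof of Theorem \ref{main}: Part (3)}

\subsection{Invariant subvarieties}

We extend $\partial$ to $\kb$ and $\xi$ to $G_{\kb}$. A closed subvariety is
\emph{invariant} under a derivation if its ideal sheaf is stable. We use Manin's
Theorem of the Kernel in the following form.

\begin{thm}[Manin \cite{Man}, Chai \cite{Cha}]\label{kernel}
Consider an abelian scheme over a smooth complex algebraic curve, none of whose
geometric simple factors is isotrivial. Suppose that, on some disc, a logarithm of a
section is a linear combination of the periods with constant complex coefficients.
Then the section is torsion.
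\end{thm}

The next proposition is a known consequence of the differential proofs of the
Mordell--Lang Conjecture. We include the argument with jets, due to Pillay and
Ziegler \cite{Pil,PZ}.

\begin{propo}\label{invariant}
Let $Y\ne G_{\kb}$ be an irreducible closed subvariety of $G_{\kb}$, invariant under
$\xi$. Then the image of $Y$ in $A_{\kb}$ lies in a proper algebraic subgroup.
\end{propo}

\begin{proof}
Let $H$ be the stabilizer of $Y$. Put $G'=G/H$ and $Y'=Y/H$, and let $A'$ be the
quotient of $A$ by the image of $H$. If $A'=0$, then $G'$ is a vector group. The
universal vector extension has no non-zero vector quotient, so in this case $H=G$
and $Y=G$. Hence $A'\ne0$. Let $B\subset A'$ be the abelian subvariety generated by
the differences of points in the image of $Y'$. We claim that $B=0$.

Embed the field $k_1$ of Lemma \ref{direction} in $\C$. All these objects spread out
over a smooth complex curve, \'etale over the $t_1$-line. After shrinking the curve,
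for every point $s$ the variety $Y_s$ is irreducible with stabilizer $H_s$, and $B_s$
is generated by the differences of points in the image of $Y'_s$. Let $s,s'$ lie in a
small disc. The flow of $\xi$ is an isomorphism of complex Lie groups
$G_s\to G_{s'}$ which maps $Y_s$ onto $Y_{s'}$. It induces an isomorphism
$\gamma:G'_s\to G'_{s'}$ which maps $Y'_s$ onto $Y'_{s'}$.

For a smooth point $z$ of $Y'_s$, let $J_r(z)$ be the image of the ideal of $Y'_s-z$
in $\cO_{G'_s,0}/\fm^r$. This defines an algebraic morphism $J_r$ from the smooth
locus of $Y'_s$ to a Grassmannian. If $J_r(z)=J_r(z')$ for all $r$, then
$Y'_s-z=Y'_s-z'$. As $Y'_s$ has trivial stabilizer, $z=z'$. By Noetherianity, $J_r$
is injective for large $r$, and therefore birational onto its image. The same holds
at $s'$.

The map $\gamma$ is only analytic. However, it induces a linear isomorphism between
the finite-dimensional spaces $\cO/\fm^r$. The resulting algebraic isomorphism of
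Grassmannians identifies the images of the two maps $J_r$. Thus $Y'_s$ and $Y'_{s'}$
are birational, and their smooth projective models have the same Albanese variety.

So all the $B_s$, for $s$ in the disc, are quotients of one abelian variety. It has
countably many polarized quotients, hence the moduli map of $B$ is constant. Then $B$
is defined over $k_1$. As $B$ is isogenous to an abelian subvariety of $A_{\kb}$,
Lemma \ref{direction} gives $B=0$.

The image of $Y$ in $A'$ is therefore a single point $\beta$. Take a class in
$H_1(A_s,\C)$ which represents a point of $Y_s$, and transport it over the disc. It
stays in $Y$, so its image in $A'$ is $\beta$. This expresses a logarithm of $\beta$
as a constant combination of periods. By Theorem \ref{kernel}, $\beta$ is torsion.
Since $A'\ne0$, the preimage of $\Z\beta$ is a proper algebraic subgroup of $A_{\kb}$.
\end{proof}

\subsection{The zero estimate}

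It is not enough to know that $\varphi\ne0$. We must also control the locus on which
all derivatives of $\varphi$ vanish, in every characteristic.

\begin{propo}\label{zero}
Let $F$ be as in Proposition \ref{aux}. At least one of the following holds.
\begin{itemize}
\item[i.] There is $y\in A(\kb)$ with $\|y\|\le T^c$ such that $y-Q$ lies in a proper
algebraic subgroup.
\item[ii.] The ideal of $R^\natural$ generated by the $\xi_Q^jF$, for $j\ge0$,
contains a non-zero $\rho\in R$ with $s(\rho)\le T^c$.
\end{itemize}
\end{propo}

\begin{proof}
The generators of $R^\natural$ embed $\Spec R^\natural$ in an affine space
$\mathbb{A}^a$. By (\ref{xiQ}), $\xi_Q$ lifts to a polynomial vector field on
$\mathbb{A}^a$ whose degree is bounded independently of $Q$. We can take its
$t_1$-component equal to $1$, so that it has no zero.

We use the following estimate of Gabrielov \cite{Gab}. Consider a polynomial vector
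field on $\C^a$ and a trajectory through a non-singular point. A polynomial of degree
$\Delta\ge1$ either vanishes on the trajectory, or has order $O(\Delta^{2a})$ at the
point. The constant depends only on $a$ and on the degree of the vector field. Since
$\kb$ embeds in $\C$, we get an integer $j_0\le T^c$ such that
$$X=\{z\in G_U(\kb) : (\xi_Q^jF)(z)=0\text{ for }0\le j\le j_0\}$$
is the common zero set of all the $\xi_Q^jF$. For $j\le j_0$ we have
$s(\xi_Q^jF)\le T^c$. We distinguish two cases.

\smallskip
Case (1): $X$ is empty. Lift the $\xi_Q^jF$, for $j\le j_0$, to polynomials over $R$
in $\nu+g$ variables, and add a fixed system of equations of $\cU$. We obtain at most
$T^c$ polynomials $P_i$ without common zero over $\kb$. Their degrees and the sizes
of their coefficients are at most $T^c$. The number of variables is fixed, so the
effective Nullstellensatz \cite{Kol} gives an identity $1=\sum C_iP_i$ over $k$ with
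$\deg C_i\le T^c$. This is a linear system for the coefficients of the $C_i$, with at
most $T^c$ equations and unknowns. By Cramer's rule, it has a solution whose common
denominator is a non-zero minor $\rho\in R$. Then $s(\rho)\le T^c$ and ii. holds.

\smallskip
Case (2): $X$ is not empty. We first find a point of small height in $X$. The
equations of $X$ define a closed subset of
$\Spec(R^\natural\otimes\Q)\subset\mathbb{A}^a_\Q$. One of its components dominates
the space $\mathbb{A}^d_\Q$ with coordinates $t_1,\dots,t_d$. By B\'ezout's Theorem,
this component has degree at most $T^c$.

If its dimension exceeds $d$, some coordinate on it is transcendental over
$\Q(t_1,\dots,t_d)$. We set this coordinate equal to a general rational number and
take a component which still dominates $\mathbb{A}^d_\Q$. The degree does not
increase. Repeating this, we reach a subvariety of dimension $d$ and degree at most
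$T^c$ which dominates $\mathbb{A}^d_\Q$. Its generic point gives a point
$z=(y,\nabla)\in X$. By projection to $\mathbb{A}^{d+1}_\Q$, each $f_i(y)$ is a root
of a non-zero polynomial over $\Q[t_1,\dots,t_d]$ of total degree at most $T^c$.
Hence $\hat h(y)\le T^c$.

Now $X$ is the zero set of a $\xi_Q$-stable ideal in characteristic zero. So its
components, and their closures in $G_{\kb}$, are invariant under $\xi_Q$. Let $Y$ be
such a closure containing $z$. Since $F\ne0$, we have $Y\ne G_{\kb}$. The translate
$Y-Q^\natural$ is invariant under $\xi$. By Proposition \ref{invariant}, $y-Q$ lies in
a proper algebraic subgroup, and i. holds.
\end{proof}

\section{The proof of Theorem \ref{main}: Conclusion}

\subsection*{From derivatives to multiplicities}

\begin{lem}\label{length}
Let $\mu\ge1$, and let $\fp$ be a minimal prime over an ideal $I\subset R$. Suppose
that $\mu!\notin\fp$, that $\partial\fp\not\subset\fp$, and that
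$\partial^jI\subset\fp$ for $0\le j\le\mu$. Then
$$\mult_{V(\fp)}(I,\Spec R)>\mu .$$
\end{lem}

\begin{proof}
For $0\le i\le\mu$, let $\mathfrak{a}_i$ be the set of $f\in R_\fp$ with
$\partial^jf\in\fp R_\fp$ for all $j\le i$. By the Leibniz rule these are proper
ideals, and $I\subset\mathfrak{a}_\mu$. Take $f\in\fp$ with $\partial f\notin\fp$.
Then $f^i\in\mathfrak{a}_{i-1}\setminus\mathfrak{a}_i$ for $1\le i\le\mu$, because
$\partial^i(f^i)\equiv i!\,(\partial f)^i$ modulo $\fp$. Hence
$\len R_\fp/IR_\fp>\mu$. In a regular local ring, the multiplicity of an ideal of
finite colength is at least its colength.
\end{proof}

We apply the lemma to a chain of ideals, as in Philippon's zero estimate \cite{Phi}
and Faltings's Product Theorem \cite{Fal}.

\begin{proof}[{\bf Proof of Proposition \ref{cover}}]
Take $m$, $F$ and $\varphi$ from Proposition \ref{aux}. We follow the two
alternatives of Proposition \ref{zero}.

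Suppose that i. holds. Proposition \ref{approx} gives a non-zero endomorphism $u$
with $\|u(Q)\|\ll T^c+N/T\ll N/T$. As $Q$ is weak-transverse, $u(Q)\ne0$. So
$\psi_{u(Q),i}\ne0$ for some $i\ge1$. This function vanishes on $Z(Q)$ and has size
$O(N^2/T^2)$. By (\ref{section}), the components $Y$ of its zero set satisfy
$$\sum_Yw(Y)N^{2\dim Y}\ll\frac{N^2}{T^2}\,N^{2n-2}\le N^{2n-\delta}.$$

Suppose that ii. holds. The components of $V(m!\,\rho)$ have dimension $n-1$ and
total weight at most $T^c$. We put them in the cover, and they contribute at most
$T^cN^{2n-2}\le N^{2n-\delta}$.

Let $x$ be a closed point of $Z(Q)$ outside $V(m!\,\rho)$, with maximal ideal
$\fm_x$. We claim that
\begin{equation}\label{nostable}
\text{no prime ideal $\fp$ with $\varphi\in\fp\subset\fm_x$ is stable under
$\partial$.}
\end{equation}
Indeed $\psi_0\notin\fm_x$. If $\fp$ were stable, the ideal $\fp R[1/\psi_0]$ would
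contain $F(Q^\natural)$ and all its derivatives. By (\ref{intertwine}) it would
contain all $(\xi_Q^jF)(Q^\natural)$, and hence $\rho$. This contradicts
$\rho\notin\fm_x$. Taking $\fp=0$, we see in particular that $\varphi\neq0$.

Put $\mu=\lfloor(m-1)/n\rfloor$, so that $\mu\gg T^g$. For $0\le i\le n$ define
$$I_i=(\partial^j\varphi : 0\le j\le i\mu)\subset R.$$
By Proposition \ref{aux} i., the point $x$ lies in every $V(I_i)$. Let $d_i$ be the
largest dimension of a component of $V(I_i)$ through $x$. Then
$$n-1\ge d_0\ge d_1\ge\dots\ge d_n\ge0,$$
so $d_i=d_{i+1}$ for some $i<n$. Hence $V(I_i)$ and $V(I_{i+1})$ have a common
component $Y=V(\fp)$ through $x$. For $j\le\mu$ we have
$\partial^jI_i\subset I_{i+1}\subset\fp$. By (\ref{nostable}) and Lemma \ref{length},
$$\mult_Y(I_i,\Spec R)>\mu .$$

We complete the cover by all components of the $V(I_i)$, for $i<n$, along which $I_i$
has multiplicity greater than $\mu$. The ideals $I_i$ are generated by elements of
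size $O(TN^2)$. By Lemma \ref{bezout}, these components contribute
$$\sum_Yw(Y)N^{2\dim Y}\ll\frac1\mu\sum_{q=0}^n(TN^2)^q\,N^{2(n-q)}
\ll T^{n-g}N^{2n}.$$
Since $g>n$, this is at most $N^{2n}/T\le N^{2n-\delta}$.
\end{proof}

By Part (0), the proof of Theorem \ref{main} is complete.

\section{Subgroup schemes and orders modulo primes}

\begin{proof}[{\bf Proof of Theorem \ref{subgroups}}]
The scheme $\cV$ is an arithmetic variety. Since it dominates $\cS$, the generic fibre
of $\cA\times_\cS\cV\to\cV$ has no isotrivial factor. Let $P$ be the tautological
section. The algebraic subgroups of $A$ over any extension of $\kb$ are defined over
$\kb$. So the hypothesis on $\cV$ means that $P$ is weak-transverse. For $u$ as in
the statement,
$$r(u(P))=\dim u(A)>\dim\cV,\qquad\|u(P)\|\ll|u|,\qquad Z(u(P))=\cV\cap\ker u .$$
Apply Theorem \ref{main} over the base $\cV$.
\end{proof}

For Theorem \ref{orders} we must first remove the torsion values of characteristic
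zero.

\begin{thm}[Gao--Habegger \cite{GH}]\label{rmm}
Consider an abelian scheme of relative dimension $g$ over a smooth irreducible
quasi-projective variety $S$ over $\overline\Q$. Let $P$ be a section whose multiples
are Zariski dense. If $\dim S<g$, then the points of $S(\overline\Q)$ at which $P$ is
torsion are not Zariski dense.
\end{thm}

\begin{proof}[{\bf Proof of Theorem \ref{orders}}]
We may assume $\cS$ affine and smooth over $\Z$. Apply Theorem \ref{rmm} to the
components of $\cS_{\overline\Q}$, which have dimension $n-1<g$. We find a dense
affine open $\cS^\circ$ such that $P$ is torsion at no point of
$\cS^\circ(\overline\Q)$. We shrink it so that Lemma \ref{coord} i. holds for
$\Gamma=\Z P$.

For $N\ge1$, each component of $Z(NP)\cap\cS^\circ$ lies over a single prime, and has
weight at least $\log2$. By Lemma \ref{bezout}, there are $O(N^{2n-2})$ components of
positive dimension. By Theorem \ref{main}, there are $O(N^{2n-\delta_0})$ isolated
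points, for some $0<\delta_0\le1$. Sum over $N\le N_0$. There are
$O(N_0^{2n+1-\delta_0})$ primes $p$ for which $P$ has order at most $N_0$ at some point
of $\cS^\circ(\overline{\mathbb{F}}_p)$.

Choose $\delta>0$ such that
$$\vartheta=\Big(\frac1{2n+1}+\delta\Big)(2n+1-\delta_0)<1,$$
and take $N_0=X^{\frac1{2n+1}+\delta}$. The conclusion then fails for at most
$O(X^\vartheta)$ primes $p\le X$. Hence the exceptional primes have density zero.
\end{proof}

\end{document}
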